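\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\title{$L^2$ holomorphic forms on Galois coverings\\ of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\theorembodyfont{\rmfamily}
\newtheorem{defi}[prop]{Definition}

\newcommand{\qed}{\unskip\nobreak\quad\ensuremath\square\medskip}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\tX}{\tilde X}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}
\maketitle

\begin{abstract}
Atiyah's index theorem produces $L^2$ holomorphic forms on a covering
only when an Euler characteristic is already known to be nonzero. We
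produce them from a hypothesis on the Galois group alone.

Let $\tX\to X$ be a Galois covering of a compact K\"ahler manifold of
dimension $n$. Assume that its group is acylindrically hyperbolic, for
instance non-elementary word-hyperbolic. Let $d$ be its
$\Gamma$-dimension, or Shafarevich dimension. Then:
\begin{enumerate}
\item $\tX$ carries a nonzero $L^2$ holomorphic $d$-form, and none of
lower degree.
\item If $d=n$, then $\chi(X,K_X)>0$ and $X$ is projective of general type.
\item $d$ is invariant under K\"ahler deformations of $X$.
\end{enumerate}
For these groups, this proves Koll\'ar's conjecture on $\chi(X,K_X)$ with
strict inequality, and the conjecture of Campana and Claudon on the
$\Gamma$-dimension. No curvature condition, linear representation or
holomorphic convexity is assumed.

We first show that a bounded plurisubharmonic extremal function decays
along almost every orbit. A Monge--Amp\`ere envelope then gives an
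increasing relation between finitely many bounded plurisubharmonic
functions. This relation supplies the weights for an $L^2$ estimate,
which detects a nonzero cohomology class.
\end{abstract}

\section{Introduction}

The $L^2$ methods of Gromov \cite{Gro} and Koll\'ar \cite{Kol} aim to
deduce properties of a compact K\"ahler manifold $X$ from its fundamental
group, by way of square integrable holomorphic sections on a Galois
covering $\tX$. Eyssidieux \cite{Eys3} attached Von Neumann invariants
$h^q_2(\tX,{\cal F})$ to every coherent sheaf ${\cal F}$ on $X$, and
extended Atiyah's index theorem \cite{Ati} to them. To apply this theory
one must know when the invariants are nonzero. There are general answers
for $K_X\otimes L$ with $L$ positive \cite{Eys2}, \cite{Tak}. For the
sheaves $\Omega^p_X$ themselves, the known answers need additional
geometric or cohomological input.\footnote{Gromov \cite{Gro} obtains $L^2$
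canonical forms when the K\"ahler form has a bounded primitive on $\tX$;
see \cite{Eys1}, \cite{BDET} for weaker conditions of this kind. A bounded
strictly plurisubharmonic function can also be used \cite{BD}. In degree
one, $L^2$ forms and fibrations over curves come from the first $L^2$
Betti number or from ends \cite{ABR}, \cite{NR}, \cite{DG}.}

Let $n=\dim X$, and let $\Gamma$ be the Galois group. The
{\em $\Gamma$-dimension} $d$ of the covering is the codimension of the
largest compact irreducible subvariety through a very general point of
$\tX$ \cite{Cam}, \cite{Kol}. For the universal covering, $d=n$ means
that $\pi_1(X)$ is generically large. Two conjectures concern this
invariant.

Koll\'ar \cite[18.12.1]{Kol} conjectured that $d=n$ implies
$\chi(X,K_X)\ge0$. Deng and Wang \cite{DW}, following Jost and Zuo
\cite{JZ}, proved this for projective manifolds with a generically large
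complex linear representation. Their method is a vanishing theorem, and
does not decide whether the inequality is strict.

Campana and Claudon \cite{Cla} conjectured that $d$, for the universal
covering, is constant in K\"ahler families; see also \cite[18.4]{Kol} and
\cite{OKR}. Claudon treated surfaces and certain threefolds. Deng, Mese
and Wang \cite{DMW} proved constancy for rigid integral reductive groups,
and lower semicontinuity in projective families with linear fundamental
group.\footnote{A statement for all projective families was announced in
arXiv:0706.3318. The later papers \cite{Cla}, \cite{DMW} treat it as a
conjecture.}

The purpose of this article is to construct $L^2$ holomorphic forms under
a purely group-theoretic hypothesis. We introduce a class of groups that
we call {\em dispersive}. It is closed under extensions and contains all
acylindrically hyperbolic groups. It also contains the finitely generated
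linear groups, over any field, that have no infinite solvable normal
subgroup. For $\Gamma$ infinite and dispersive we prove:
\begin{enumerate}
\item $h^0_2(\tX,\Omega^d_X)>0$, and $h^0_2(\tX,\Omega^p_X)=0$ for $p<d$
(Theorem \ref{main}).
\item If $d=n$, then $\chi(X,K_X)>0$ and $X$ is projective of general
type (Theorem \ref{euler}).
\item $d$ is constant in every family of compact K\"ahler manifolds
containing $X$ (Theorem \ref{deform}).
\end{enumerate}
The main point is the existence statement in 1. We assume neither that the
K\"ahler class is exact on $\tX$ nor that $\tX$ is holomorphically convex.
The latter can fail even for the universal covering of a surface
\cite{OAI}.

The article is organized as follows.

Section 2 fixes notation and collects the standard analytic tools.

Section 3 defines dispersive groups and gives the examples.

Section 4 studies the bounded plurisubharmonic extremal function $u$ of a
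relatively compact open subset of $\tX$. A polynomial volume bound for
almost plurisubharmonic functions gives a mean on $\Gamma$ whose
translates are controlled by $u$. For dispersive groups this forces $u$ to
tend to zero along almost every orbit.

Section 5 is the core of the paper. The bounded plurisubharmonic functions
on $\tX$ may be discontinuous. Their gradients may span a space of
dimension $r<n$, and no holomorphic foliation is known in advance to
account for this degeneracy. We show that finitely many of them satisfy an
increasing relation on a set where the rank is $r$. Near a point of this
relation, a convex increasing function of them behaves like a quadratic
well. Localizing in the well, as in Witten's deformation, we obtain an
$L^2$ holomorphic $r$-form. The passage from Monge--Amp\`ere equations to
envelopes in Sections 4 and 5 is Berman's zero temperature limit
\cite{Ber}.

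Section 6 identifies $r$ with $d$ by an argument of Gromov
\cite[3.2]{Gro}, and deduces statements 2 and 3.

Some hypothesis on $\Gamma$ is necessary. The universal covering of a
torus has no nonzero $L^2$ holomorphic form. There are also threefolds of
general type with $d=3$ and $\chi(X,K_X)=0$ \cite{EL}. For aspherical $X$,
an infinite amenable normal subgroup of $\pi_1(X)$ forces all $L^2$ Betti
numbers to vanish \cite{ChG}. Dispersive groups have no such subgroup. We
have not been able to prove statements 1--3 under this weaker hypothesis
alone.

\section{Conventions, notation}

\subsection{Coverings}

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of
dimension $n$, and $\tX\to X$ is a connected unramified Galois covering
with infinite group $\Gamma$. We also write $\omega$ for the lifted form.
Volumes and integrals of functions are taken with respect to $\omega^n$,
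which also identifies forms of top degree with functions. We put
$dd^c=i\partial\db$ and fix a relatively compact open set $U\subset\tX$
with $\Gamma U=\tX$.

Since $\tX$ has bounded geometry, it has smooth compactly supported
functions $g$ with values in $[0,1]$, equal to $1$ on any given compact
set, and with $\sup|dd^cg|$ as small as we wish. We call them
{\em slow cutoffs}.

Let ${\cal H}^p$ be the space of $L^2$ holomorphic $p$-forms on $\tX$. Its
Von Neumann dimension is $h^0_2(\tX,\Omega^p_X)$, and vanishes only if
${\cal H}^p=0$. We use the Hodge theory of complete K\"ahler manifolds
\cite[\S1]{Gro}. The elements of ${\cal H}^p$ are closed, and are the
$L^2$ harmonic $(p,0)$-forms. Multiplication by $\omega^q$ identifies
${\cal H}^{n-q}$ with the reduced $L^2$ Dolbeault cohomology in bidegree
$(n,q)$.

By \cite{Cam}, the complement of a nowhere dense closed analytic subset of
$\tX$ has a proper holomorphic submersion with connected fibres onto a
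manifold of dimension $d$. Every compact irreducible subvariety through a
very general point lies in a fibre. This map is the {\em $\Gamma$-reduction}.

\subsection{Plurisubharmonic functions}

A quasi-plurisubharmonic function $v$ is {\em $\ep\omega$-psh} if
$\ep\omega+dd^cv\ge0$. We use Bedford--Taylor theory freely, in particular
the Chern--Levine--Nirenberg inequalities \cite{BT}, \cite{GZ}. Recall two
facts. First, the $\omega$-psh functions $v\le0$ on $\tX$ with
$\sup_Uv\ge-1$ form a relatively compact subset of $L^p_{loc}$ for every
finite $p$. Second, if $\varphi,\psi$ are bounded and $\ep\omega$-psh, and
$\{\varphi<\psi\}$ is relatively compact, the comparison principle gives
\begin{equation}\label{comparison}
\int_{\{\varphi<\psi\}}(\ep\omega+dd^c\psi)^n\le
\int_{\{\varphi<\psi\}}(\ep\omega+dd^c\varphi)^n .
\end{equation}

\paragraph{A Monge--Amp\`ere equation}

\begin{lem}\label{CY}
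Let $\ep,\lambda>0$, and let $F\ge0$ be smooth with compact support. There
is a smooth function $\varphi$ on $\tX$ with
$$
\ep\omega+dd^c\varphi>0,\qquad
(\ep\omega+dd^c\varphi)^n=e^{\lambda\varphi+F}\ep^n\omega^n .
$$
It tends to $0$ at infinity and satisfies $-\sup F\le\lambda\varphi\le0$.
\end{lem}
\pf On a complete K\"ahler manifold of bounded geometry, this equation has
a unique solution that is bounded with all its derivatives and defines a
uniformly equivalent metric \cite[Theorem 4.4]{CY}. Any limit of
translates $\varphi\circ\gamma$, with $\gamma\to\infty$, is such a solution
for $F=0$, and is therefore zero. The bounds follow from the maximum
principle. \qed

\paragraph{Regularization}

A bounded psh function has its gradient in $L^2_{loc}$. For a finite family
$\bw=(w_a)$ of such functions and an ordered set of indices $I$, we write
$\partial w_I=\bigwedge_{a\in I}\partial w_a$. This product is defined
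pointwise almost everywhere.

\begin{lem}\label{reg}
There are uniformly bounded smooth functions $w_{a,j}\ge w_a$ on $\tX$,
with $dd^cw_{a,j}\ge-\omega/j$, that converge to $w_a$ almost everywhere
and have the following properties.
\begin{enumerate}
\item $\partial w_{I,j}\to\partial w_I$ in $L^2_{loc}$ for every $I$.
\item There are K\"ahler forms $\beta_j$, a constant $c>0$ and a Radon
measure $\mu$ such that, for large $j$,
$$
\beta_j\ge c\Big(\omega+\sum_a i\partial w_{a,j}\wedge\db w_{a,j}
+\sum_a(dd^cw_{a,j}+2\omega/j)\Big),
$$
and such that
$$
\limsup_j\int_KG(\bw_j)\,\beta_j^n\le\int_KG(\bw)\,d\mu
$$
for every compact set $K$ and every bounded upper semicontinuous $G\ge0$.
\end{enumerate}
\end{lem}
\pf We may assume $0\le w_a\le1$. On a relatively compact open set, a
bounded psh function is a decreasing limit of smooth $\delta\omega$-psh
functions with $\delta\to0$ \cite[Theorem 2]{BK}. Take a slow cutoff $g$,
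and such an approximant $w'\le2$ of $w_a$ near its support. The regularized
maximum of $w'$ and $4-6g$ extends smoothly to $\tX$, and equals $w'$ where
$g=1$. A diagonal choice gives functions $w_{a,j}$ converging to $w_a$
almost everywhere and locally in capacity.

Put
$$
\beta_j=2\omega+dd^c\sum_ae^{w_{a,j}},\qquad
\mu=\Big(2\omega+dd^c\sum_ae^{w_a}\Big)^n .
$$
The lower bound for $\beta_j$ is immediate. For continuous $G$, convergence
in capacity gives $G(\bw_j)\beta_j^n\to G(\bw)\mu$ weakly \cite{Xing},
\cite[Ch.~4]{GZ}. Approximation from above proves 2.

For 1, let $v=w_{a,j}-w_{a,j'}$ and $T=(\beta_j+\beta_{j'})^{n-1}$. For a
cutoff $g$,
$$
\int g\,i\partial v\wedge\db v\wedge T
=\int\big(\tfrac12v^2dd^cg-gv\,dd^cv\big)\wedge T
\le C\int_{{\rm supp}\,g}|v|\,(\beta_j+\beta_{j'})^n .
$$
The last measures are uniformly dominated by capacity, so this tends to $0$
as $j,j'\to\infty$. If $\theta$ is a product of at most $n-1$ forms
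$\partial w_{b,j}$ or $\partial w_{b,j'}$, then
$|\partial v\wedge\theta|^2\le C\,i\partial v\wedge\db v\wedge T$. Changing
one factor at a time, we see that $\partial w_{I,j}$ is Cauchy in
$L^2_{loc}$. The case $|I|=1$ identifies the limit. \qed

\subsection{An $L^2$ estimate}

We need H\"ormander's estimate for weights that are only almost psh. If
$\Theta$ is a real $(1,1)$-form and $\xi$ is a $(p,0)$-form with $p<n$, put
$$
\Theta[\xi]=\Theta\wedge i^{p^2}\xi\wedge\bar\xi\wedge\omega^{n-p-1}.
$$
This is a Hermitian form in $\xi$, semipositive when $\Theta\ge0$.

\begin{lem}\label{hormander}
Let $\varphi$ be smooth and bounded, let $\delta>0$, and assume that
$\Theta=dd^c\varphi+\delta\omega>0$. Let $y$ be a smooth, compactly
supported, $\db$-closed $(n,q+1)$-form, with $0\le q<n$. Suppose that a
function $J$ satisfies $|y\wedge\bar\xi|^2\le J\,\Theta[\xi]$ pointwise,
for all $\xi$ of type $(n-q-1,0)$. Then $y=\db z+\sqrt\delta\,z'$ with
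$$
\int(|z|^2+|z'|^2)e^{-\varphi}\le C_n\int Je^{-\varphi}.
$$
\end{lem}
\pf Write an $(n,q+1)$-form as $v=\xi\wedge\omega^{q+1}$, and use norms with
weight $e^{-\varphi}$. The Bochner--Kodaira inequality on a complete
manifold \cite[Ch.~VIII]{Dem} reads
$$
c_n\int\Theta[\xi]e^{-\varphi}\le
\|\db v\|^2+\|\db^*v\|^2+\delta\|v\|^2 .
$$
For $v$ in the domain of $\db^*$, apply it to the projection of $v$ on
$\ker\db$. We obtain
$|\langle y,v\rangle|^2\le
C_n(\int Je^{-\varphi})(\|\db^*v\|^2+\delta\|v\|^2)$.
The Hahn--Banach theorem gives $z$ and $z'$. \qed

\section{Dispersive groups}

\subsection{Definition and first properties}

A {\em mean} on a countable group is a finitely additive probability measure
defined on all subsets. It is {\em quasi-invariant} if the left translates
of a null set are null.

\begin{defi}
A countable group $G$ is {\em dispersive} if, for every quasi-invariant mean
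$\nu$ and every infinite subset $\Lambda\subset G$, there is $E\subset G$
with
$$
\nu(E)>0,\qquad \inf_{\gamma\in\Lambda}\nu(\gamma E)=0 .
$$
\end{defi}

One may push $\nu$ forward by an orbit map and look for $E$ in any $G$-set.
Finite groups are vacuously dispersive.

\begin{prop}\label{closure}
Extensions, finite subdirect products and finite index overgroups of
dispersive groups are dispersive. A dispersive group has no infinite
amenable normal subgroup.
\end{prop}
\pf A set $E$ exists if $\Lambda$ has infinite image in a dispersive
quotient. It also exists if $\Lambda\cap Hg$ is infinite for some $g$ and
some dispersive subgroup $H$. Indeed, push $\nu$ forward by a left
$H$-equivariant map $G\to H$, find a set $E'$ for $\Lambda g^{-1}\cap H$,
and translate its preimage by $g^{-1}$. These two remarks prove the first
assertion.

Let $\nu_0$ be an invariant mean on an amenable normal subgroup $N$, viewed
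as a mean on $G$. Choose numbers $a_g>0$ with sum $1$. Then
$\nu(E)=\sum_ga_g\nu_0(gE)$ is quasi-invariant under $G$ and invariant under
$N$. So $N$ is finite if $G$ is dispersive. \qed

\subsection{Examples}

\paragraph{Acylindrically hyperbolic groups}

Such a group has a non-elementary acylindrical action on a geodesic
hyperbolic space $Y$. Acylindricity implies that, for every $L$, only
finitely many elements move each of two sufficiently distant points by at
most $L$. The group contains infinitely many pairwise independent
loxodromic elements \cite[Theorem 1.1]{Osi}.

\begin{prop}\label{acyl}
Acylindrically hyperbolic groups are dispersive.
\end{prop}
\pf Fix $o\in Y$ and push $\nu$ forward to $Y$. Put $|t|={\rm dist}(o,to)$.
Let $\delta$ be the constant in the hyperbolicity inequality for Gromov
products. Define the shadow
$$
S(t)=\{y\in Y:\ (y|to)_o\ge|t|/2\}.
$$
Since $(y|t^{-1}o)_o+(ty|to)_o=|t|$, we have
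$t(Y\setminus S(t^{-1}))\subset S(t)$. Hence $\nu(S(t))=0$ implies
$\nu(S(t^{-1}))=1$.

Choose four independent loxodromic elements $f_1,\dots,f_4$. For large $M$
the sets $S(f_a^{-M})$ are disjoint, so at most one of the sets
$S_a=S(f_a^M)$ is null. It is therefore enough to show, for two values of
$a$ and all large $M$, that infinitely many translates $\gamma S_a$, with
$\gamma\in\Lambda$, are pairwise disjoint.

Suppose first that $|\gamma|\le L$ on $\Lambda$. If $\gamma S_a$ meets
$\gamma'S_a$, put $k=\gamma^{-1}\gamma'$. Then $|k|\le2L$, and
$y,ky\in S_a$ for some $y$. Let $z$ be the midpoint of $[o,f_a^Mo]$, and let
$D={\rm dist}(o,z)$. We have $(ky|z)_o\ge D-\delta$ and
$(ky|kz)_o\ge D-\delta-2L$. Thus ${\rm dist}(z,kz)\le6L+4\delta$. For large
$M$, acylindricity leaves finitely many possibilities for $k$. Each
translate then meets only finitely many others, which suffices.

Suppose now that $|\gamma|$ is unbounded on $\Lambda$. By independence there
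is a constant $C$ with the following property: for each $y\in Y$, all
indices $a$ but at most one satisfy $\sup_M(y|f_a^Mo)_o\le C$. Choose
$\gamma_i\in\Lambda$ with $|\gamma_{i+1}|>|\gamma_i|+2C+2\delta$. By Ramsey's
theorem, after extraction, two fixed values of $a$ satisfy this bound for all
the points $\gamma_j^{-1}o$ and $\gamma_i^{-1}\gamma_jo$ with $i<j$. Take
such an $a$ and a large $M$. A point $y\in\gamma_iS_a\cap\gamma_jS_a$ would
satisfy
$$
(y|\gamma_jo)_{\gamma_io}\le C+\delta,\qquad
(y|o)_{\gamma_jo}\le C+\delta .
$$
The second inequality gives $(y|\gamma_jo)_o\ge|\gamma_j|-C-\delta$. Hence
$(y|\gamma_jo)_{\gamma_io}\ge|\gamma_j|-|\gamma_i|-C-\delta$, which
contradicts the first. \qed

\paragraph{Linear groups}

These groups can also be studied through harmonic maps, as in \cite{DW} and
\cite{DMW}. We include them because the same method covers them.

\begin{prop}
A finitely generated linear group with no infinite solvable normal subgroup
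is dispersive.
\end{prop}
\pf Pass to the identity component of the Zariski closure, and then to the
simple factors of its adjoint semisimple quotient. By Proposition
\ref{closure}, we may assume that our group $G$ is Zariski dense in a
connected simple group, embedded irreducibly in $SL_m$.

An infinite subset of a finitely generated domain becomes unbounded under
some embedding in a local field $k$ \cite[Lemma 2.1]{BG}. So we may assume
that $\Lambda$ is unbounded in $SL_m(k)$. Push $\nu$ forward to
${\mathbb P}(k^m)$, and let $\bar\nu$ be the associated Radon probability
measure. Its support is $G$-invariant.

By Furstenberg's lemma \cite[Lemma 3.2.1]{Zim}, there are
$\gamma_i\in\Lambda$ such that $(\gamma_i^{-1})_*\bar\nu$ converges to a
measure carried by a union $W$ of two proper projective subspaces. By
irreducibility and connectedness, $W$ contains no $G$-orbit. Some point of
the support of $\bar\nu$ therefore has a closed neighbourhood $E$ disjoint
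from $W$. Then $\nu(E)>0$ and
$\nu(\gamma_iE)\le\bar\nu(\gamma_iE)\to0$. \qed

\section{The extremal function of a covering}

\subsection{A volume bound}

\begin{lem}\label{volume}
There is a constant $C$ such that, for every $0<\ep\le1$, some
$\ep\omega$-psh function $\varphi_\ep$ on $\tX$ satisfies
$$
-1\le\varphi_\ep\le0,\qquad \varphi_\ep|_U=-1,\qquad
\Vol\{\varphi_\ep<0\}\le C\ep^{-n}.
$$
\end{lem}
\pf Fix a cutoff $g$ equal to $1$ on $U$. Apply Lemma \ref{CY} with
$F=\lambda g$. The solution $\varphi$ has values in $[-1,0]$. By the
Chern--Levine--Nirenberg inequality, the mass of
$(\ep\omega+dd^c\varphi)^n$ on the support of $g$ is at most a constant $C$
independent of $\ep$ and $\lambda$. In particular
$\ep^n\int_Ue^{\lambda(\varphi+1)}\le C$. For $t>0$, inequality
(\ref{comparison}) with $\psi=-t$ gives
$$
\ep^n\Vol\{\varphi<-t\}\le C+e^{-\lambda t}\ep^n\Vol\{\varphi<-t\}.
$$
Let $\lambda\to\infty$ along a sequence for which $\varphi$ converges in
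$L^1_{loc}$ and almost everywhere. Apply Fatou's lemma, and then let
$t\to0$. The limit has the required properties. \qed

\subsection{Decay along orbits}

For $\delta>0$, let $v_\delta$ be the supremum of the $\delta\omega$-psh
functions that are at most $0$ on $\tX$ and at most $-1$ on $U$. Since $U$
is open, $v_\delta$ is itself $\delta\omega$-psh. As $\delta$ decreases to
$0$, it decreases to a psh function $u$, the {\em extremal function} of $U$.
We have $u=-1$ on $U$. By the maximum principle, $-1\le u<0$ everywhere.

The next statement holds for every $\Gamma$.

\begin{prop}\label{mean}
Put $N=2n+1$. For almost every $x\in U$, there are a mean $\nu$ on $\Gamma$
and a constant $c>0$ such that
$$
\nu(\gamma^{-1}E)\ge c\,|u(\gamma x)|^{2N}\,\nu(E)^2
\qquad(\gamma\in\Gamma,\ E\subset\Gamma).
$$
\end{prop}
\pf For $g\in\Gamma$, put $h(g)=-\sup_{gU}\varphi_\ep$. Then $h(1)=1$. By
Lemma \ref{volume}, $h$ is nonzero at no more than $C\ep^{-n}$ elements.
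Define a probability measure on $\Gamma$ by
$$
m_\ep(g)=h(g)^N/Z,\qquad Z=\sum_gh(g)^N\ge1 .
$$
Our choice of $N$ gives $m_\ep\{h<\sqrt\ep\}\le C\sqrt\ep$.

If $h(g)\ge\ep$, the function $\varphi_\ep\circ g/h(g)$ is nonpositive and
$\omega$-psh, with supremum $-1$ on $U$. Its norm in $L^{2N}(U)$ is therefore
uniformly bounded. Hence
$$
Q_\ep(x)=\frac1Z\sum_{h(g)\ge\ep}\frac{|\varphi_\ep(gx)|^{2N}}{h(g)^N}
$$
has uniformly bounded integral over $U$. By Fatou's lemma, for almost every
$x$ there is a sequence $\ep_j\to0$ along which $Q_{\ep_j}(x)$ is bounded.

If $h(g)\ge\sqrt\ep$, the definition of $v_\delta$ gives
$$
\varphi_\ep\circ g\le h(g)\,v_{\sqrt\ep}\quad\mbox{on }\tX .
$$
Fix $\gamma$. For small $\ep$, the supremum of $v_{\sqrt\ep}$ on
$\gamma\overline U$ is at most a fixed negative constant. So, for small
$\ep$, the condition $h(g)\ge\sqrt\ep$ implies $h(g\gamma)\ge\ep$. For every
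$E\subset\Gamma$, the Cauchy--Schwarz inequality now gives
\begin{align*}
|v_{\sqrt\ep}(\gamma x)|^N\big(m_\ep(E)-C\sqrt\ep\big)
&\le\frac1Z\sum_{g\in E,\ h(g\gamma)\ge\ep}|\varphi_\ep(g\gamma x)|^N\\
&\le Q_\ep(x)^{1/2}\,m_\ep(E\gamma)^{1/2}.
\end{align*}
Take $\nu(E)=\lim m_{\ep_j}(E^{-1})$ along a non-principal ultrafilter. \qed

\begin{coro}\label{decay}
If $\Gamma$ is dispersive, then $u(\gamma x)\to0$ as $\gamma\to\infty$, for
almost every $x\in U$.
\end{coro}
\pf The mean above is quasi-invariant, because $u<0$. For $t>0$, the
definition of a dispersive group shows that
$\{\gamma^{-1}: u(\gamma x)\le-t\}$ is finite. \qed

\section{Construction of $L^2$ holomorphic forms}

From now on $\Gamma$ is dispersive. The only consequence we use is that, for
some $x_0\in\tX$, the set
$$
\Gamma_0=\{\gamma:\ u(\gamma x_0)\le-1/2\}
$$
is finite.

Let $r$ be the largest integer for which there are bounded psh functions
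$w_1,\dots,w_r$ on $\tX$ with
$\partial w_1\wedge\dots\wedge\partial w_r\ne0$ on a set of positive measure.
Since $u$ is not constant, $1\le r\le n$.

\subsection{An increasing relation between psh functions}

Choose a relatively compact open set $\Omega$ containing $x_0$ and the sets
$\gamma^{-1}\overline U$ for $\gamma\in\Gamma_0$. Cover $\partial\Omega$ by
sets $\gamma_1^{-1}U,\dots,\gamma_k^{-1}U$, each of which meets it. Put
$u_a=u\circ\gamma_a$ for $1\le a\le k$. Then
\begin{equation}\label{surround}
\min_au_a(x_0)>-1/2,\qquad \min_au_a=-1\ \mbox{ near }\partial\Omega .
\end{equation}
Let $\kappa$ be a smooth function on $\R$ that vanishes on $(-\infty,-1/2]$
and has positive derivative on $(-1/2,\infty)$. Put
$$
f(t_1,\dots,t_k)=\prod_a\kappa(t_a),\qquad
\chi={\mathbf 1}_\Omega\,f(u_1,\dots,u_k).
$$
The function $\chi$ has compact support in $\Omega$. It is positive on a set
of positive measure, since $x_0$ is a Lebesgue point of each $u_a$.

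\begin{prop}\label{contact}
There are a bounded psh function $u_0<0$ on $\tX$ and a set
$I\subset\{1,\dots,k\}$ with $|I|=r$ such that $u_0+\chi\le0$ almost
everywhere and
$$
\int_{\Omega\cap\{u_0+\chi=0\}}|\partial u_I|^2>0 .
$$
\end{prop}
\pf Let $P_\ep$ be the largest $\ep\omega$-psh function that is at most
$-\chi$ almost everywhere. As $\ep$ decreases to $0$, it decreases to a
bounded psh function $u_0$. This function is nonpositive and not identically
zero, so $u_0<0$. Put
$\sigma=\sum_{a=1}^ki\partial u_a\wedge\db u_a$. By the definition of $r$,
we have $\sigma^{r+1}=0$ almost everywhere. We shall bound a Monge--Amp\`ere
mass from above by means of $\sigma$, and from below by $c\,\ep^{n-r}$.

\paragraph{The equation.} Regularize $u_1,\dots,u_k$ by Lemma \ref{reg}, and
define $\chi_j$ and $\sigma_j$ accordingly. By (\ref{surround}) and Hartogs'
lemma, $\min_au_{a,j}<-3/4$ on a fixed neighbourhood of $\partial\Omega$ for
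large $j$. So the $\chi_j$ are smooth and supported in a fixed compact subset
of $\Omega$. Let $g$ be a cutoff supported in $\Omega$ and equal to $1$ on
this subset.

The first derivatives of $f$ are nonnegative. Therefore $\chi_j\ge\chi$ and
$$
\ep\omega-dd^c\chi_j\le\theta_j:=\ep\omega+C_0\,g\,(\sigma_j+\omega/j),
$$
with $C_0$ independent of $\ep$ and $j$. By Lemma \ref{CY} we can solve
$$
(\ep\omega+dd^c\varphi)^n=e^{\lambda(\varphi+\chi_j)}\,\theta_j^n .
$$
At a positive maximum of $\varphi+\chi_j$ we would have
$0<\ep\omega+dd^c\varphi\le\theta_j$, contradicting the equation. Hence
$\varphi\le-\chi_j\le-\chi$, and so $\varphi\le P_\ep$.

\paragraph{The lower bound.} Take $w_1,\dots,w_r$ as in the definition of
$r$. Let $\rho$ be an increasing affine function of $\sum e^{w_a}$ with
values in $[-1,-1/2]$. By regularization,
$(dd^c\rho)^r\wedge\omega^{n-r}$ dominates a positive multiple of
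$|\partial w_1\wedge\dots\wedge\partial w_r|^2$. It thus has positive mass on
some compact set $K$.

There is $b>0$ such that $P_\ep<-b$ on $K$ for all small $\ep$. The set
$E=\{\varphi<b\rho\}$ then contains $K$. It is relatively compact, since
$\varphi$ tends to $0$ at infinity. By (\ref{comparison}),
$$
\ep^n\Vol(E)+c\,\ep^{n-r}\le
\int_Ee^{\lambda(\varphi+\chi_j)}\,\theta_j^n ,
$$
where $c>0$ is independent of $\ep$, $j$ and $\lambda$. Using the two upper
bounds for $\varphi$, we get
$$
c\,\ep^{n-r}\le\int_\Omega\min\big(1,e^{\lambda(P_\ep+\chi_j)}\big)\,
(\theta_j^n-\ep^n\omega^n).
$$

\paragraph{Passage to the limit.} By Lemma \ref{reg}, $\theta_j^n$ converges
to $(\ep\omega+C_0g\sigma)^n$ in $L^1(\Omega)$. Let $j\to\infty$ and then
$\lambda\to\infty$. Since $\sigma^{r+1}=0$, we obtain
$$
c\,\ep^{n-r}\le C\ep^{n-r}\int_{\Omega\cap\{P_\ep+\chi=0\}}
\sigma^r\wedge\omega^{n-r}+C\ep^{n-r+1}.
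$$
Up to null sets, $\{P_\ep+\chi=0\}$ decreases to $\{u_0+\chi=0\}$. Divide by
$\ep^{n-r}$ and let $\ep\to0$. This proves the proposition, because
$\sigma^r\wedge\omega^{n-r}$ is a constant multiple of
$\sum_{|I|=r}|\partial u_I|^2$. \qed

\subsection{Existence theorem}

\begin{theo}\label{exist}
${\cal H}^r\ne0$.
\end{theo}
\pf Put $q=n-r$, $\eta=\partial u_I$, $\bu=(u_0,\dots,u_k)$ and
$$
H(t)=t_0+f(t_1,\dots,t_k)\qquad(t\in\R^{k+1}).
$$
Thus $H(\bu)\le0$ almost everywhere on $\Omega$. Choose $M$ with
$\bu(\tX)\subset[-M,0]^{k+1}$, and $c_0>0$ with $u_0\le-c_0$ on
$\overline\Omega$. Consider the compact set
$$
\Sigma=\{t\in[-M,0]^{k+1}:\ H(t)=0,\ t_0\le-c_0\}.
$$
On $\Sigma$ we have $f\ge c_0$. So $t_a>-1/2$ there for $a\ge1$, and all
first partial derivatives of $H$ are at least some $c_1>0$.

Regularize $\bu$ by Lemma \ref{reg}, obtaining $\bu_j$, $\eta_j$, $\beta_j$
and $\mu$. Define two finite measures on $\R^{k+1}$:
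$$
m_0=\bu_*\big(|\eta|^2\omega^n|_\Omega\big),\qquad
m=\bu_*\big(\mu|_{\overline\Omega}\big).
$$
Proposition \ref{contact} says that $m_0(\Sigma)>0$. We assume
${\cal H}^r=0$ and prove that $m_0(\Sigma)=0$.

Fix $A\ge2$, then a number $s>0$ that is small in terms of $A$, and a point
$t\in\Sigma$. Below, $C$ denotes constants independent of $A$, $s$, $t$
and $j$.

\paragraph{The weight.} Let $\psi$ be a smooth convex function on $\R^{k+1}$
with $\psi(y)=|y|^2$ for $|y|\le2A$ and $|\nabla\psi|\le6A$ everywhere. Put
$$
\Phi(\tau)=\psi\Big(\frac{\tau-t}s\Big)+\frac{7A}{c_1s}\,dH_t(\tau-t).
$$
This function is convex, and all its first partial derivatives are at least
$1/s$. By Taylor's formula, $dH_t(\tau-t)=H(\tau)+O(|\tau-t|^2)$. Hence, for
small $s$ and $|\tau-t|\le2As$,
\begin{equation}\label{well}
\begin{array}{ll}
\Phi(\tau)\le|\tau-t|^2/s^2+1&\mbox{if }H(\tau)\le0,\\[2pt]
\Phi(\tau)\ge|\tau-t|^2/s^2-1&\mbox{if }\tau\in\Sigma,\\[2pt]
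e^{-\Phi(\tau)}\le C_A&\mbox{in all cases,}
\end{array}
\end{equation}
where $C_A$ is independent of $s$ and $t$.

The functions $\varphi_j=\Phi(\bu_j)$ are smooth and uniformly bounded on
$\tX$. They converge almost everywhere to $\varphi=\Phi(\bu)$. Put
$$
L_j=\sum_{a=0}^k(dd^cu_{a,j}+2\omega/j),\qquad
\sigma_j=\sum_{a=0}^ki\partial u_{a,j}\wedge\db u_{a,j}.
$$
For a suitable sequence $\delta_j\to0$, the forms
$\Theta_j=dd^c\varphi_j+\delta_j\omega$ satisfy
\begin{equation}\label{curv}
\Theta_j\ge s^{-1}L_j>0\ \mbox{ on }\tX,\qquad
\Theta_j\ge s^{-2}\sigma_j\ \mbox{ where }|\bu_j-t|\le2As .
\end{equation}

\paragraph{Two forms with compact support.} Fix a smooth function
$\zeta:\R^{k+1}\to[0,1]$ that equals $1$ on the unit ball and is supported in
the ball of radius $2$. Put
$$
F_0(\tau)=\zeta\Big(\frac{\tau-t}s\Big),\qquad
F(\tau)=\zeta\Big(\frac{\tau-t}{As}\Big),
$$
so that $FF_0=F_0$. We require $2As<1/4$. By (\ref{surround}), $F(\bu)$ and
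$F_0(\bu)$ then vanish near $\partial\Omega$. The same holds with $\bu_j$ in
place of $\bu$, for large $j$. Define on $\Omega$, and extend by zero,
$$
\alpha=F_0(\bu)\,\eta,\qquad b=F(\bu)\,\eta\wedge\omega^q,\qquad
b_j=F(\bu_j)\,\eta_j\wedge\omega^q .
$$
By Lemma \ref{reg}, $b_j\to b$ and $F_0(\bu_j)\eta_j\to\alpha$ in $L^2$.
Moreover $\partial u_{a,j}\wedge\eta_j$ tends in $L^2_{loc}$ to
$\partial u_a\wedge\eta$, which is zero by the maximality of $r$. Therefore
$$
\partial\alpha=0 .
$$

\paragraph{Estimate of $\db b_j$.} Let $\xi$ have type $(r-1,0)$. The product
$\db b_j\wedge\bar\xi$ has two kinds of terms.

The term in which $F$ is differentiated is supported where
$As\le|\bu_j-t|\le2As$. By (\ref{curv}), its squared modulus is at most
$$
C|\eta_j|^2\,|\partial F(\bu_j)\wedge\xi|^2
\le C|\eta_j|^2s^{-2}\sigma_j[\xi]\le C\beta_j^n\,\Theta_j[\xi].
$$

The other terms are supported where $|\bu_j-t|\le2As$. They are bounded
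multiples of $dd^cu_{a,j}\wedge\eta'\wedge\bar\xi\wedge\omega^q$, where
$a\in I$ and $\eta'=\partial u_{I\setminus a,j}$. We have
$-L_j\le dd^cu_{a,j}\le L_j$. By the Cauchy--Schwarz inequality and
(\ref{curv}), their squared moduli are at most
$$
C\,L_j[\eta']\,L_j[\xi]\le Cs\,\beta_j^n\,\Theta_j[\xi].
$$

Introduce the upper semicontinuous function
$$
G_t(\tau)=\big({\mathbf 1}_{\{As\le|\tau-t|\le2As\}}
+s\,{\mathbf 1}_{\{|\tau-t|\le2As\}}\big)\,e^{-\Phi(\tau)} .
$$
Lemma \ref{hormander} gives $\db b_j=\db z_j+\sqrt{\delta_j}\,z'_j$ with
$$
\int(|z_j|^2+|z_j'|^2)e^{-\varphi_j}\le
C\int_{\overline\Omega}G_t(\bu_j)\,\beta_j^n .
$$
Pass to a weak limit and use Lemma \ref{reg}. We find an $L^2$ form $z$ of
type $(n,q)$ with
\begin{equation}\label{solution}
\db(b-z)=0,\qquad \int|z|^2e^{-\varphi}\le C\int G_t\,dm .
\end{equation}

\paragraph{Use of the assumption ${\cal H}^r=0$.} The reduced cohomology in
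bidegree $(n,q)$ vanishes. So $b-z$ is an $L^2$ limit of forms $\db v$ with
$v$ smooth and compactly supported; for $q=0$ this means $b=z$. Since
$\db\bar\alpha=0$, we get
$\int b\wedge\bar\alpha=\int z\wedge\bar\alpha$.

By the first line of (\ref{well}), $\varphi\le5$ almost everywhere on the set
where $\alpha\ne0$. Hence
$$
\int_\Omega F_0(\bu)|\eta|^2\le
C\Big(\int_\Omega F_0(\bu)^2|\eta|^2\Big)^{1/2}
\Big(\int|z|^2e^{-\varphi}\Big)^{1/2}.
$$
Together with (\ref{solution}), this gives
\begin{equation}\label{ball}
m_0\big(B(t,s)\big)\le C\int G_t\,dm .
\end{equation}

\paragraph{Summation.} By (\ref{well}), we have $G_t\le C(e^{-A^2}+s)$ on
$\Sigma$ and $G_t\le2C_A$ everywhere. Sum (\ref{ball}) over a maximal
$s$-separated subset of $\Sigma$. The balls $B(t,s)$ cover $\Sigma$, and the
supports of the $G_t$ have multiplicity at most $CA^{k+1}$. Thus
$$
m_0(\Sigma)\le CA^{k+1}\Big((e^{-A^2}+s)\,m(\Sigma)
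+C_A\,m\{0<{\rm dist}(\cdot,\Sigma)\le2As\}\Big).
$$
The measure $m$ is finite and does not depend on $A$ or $s$. Let $s\to0$, and
then $A\to\infty$. We obtain $m_0(\Sigma)=0$, a contradiction. \qed

\section{$\Gamma$-dimension and the $L^2$ index theorem}

\subsection{The first nonvanishing degree}

\begin{lem}\label{tangent}
If $\alpha\in{\cal H}^p$ and $w$ is bounded and psh, then
$\partial w\wedge\alpha=0$ almost everywhere.
\end{lem}
\pf We may assume $p<n$. The form
$T=i^{p^2}\alpha\wedge\bar\alpha\wedge\omega^{n-p-1}$ is closed, positive and
integrable. For an exhausting sequence of slow cutoffs $g_j$,
$$
\int g_j\,e^w\,i\partial w\wedge\db w\wedge T\le
\int g_j\,dd^c(e^w)\wedge T=\int e^w\,dd^cg_j\wedge T\longrightarrow0 .
$$
The lemma follows. \qed

\begin{theo}\label{main}
Let $\tX\to X$ be a Galois covering of a compact K\"ahler manifold, with
infinite dispersive group and $\Gamma$-dimension $d$. Then
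$$
h^0_2(\tX,\Omega_X^d)>0,\qquad h^0_2(\tX,\Omega_X^p)=0\quad(p<d).
$$
\end{theo}
\pf Take $w_1,\dots,w_r$ as in the definition of $r$. By Lemma \ref{tangent},
every $L^2$ holomorphic form is divisible by
$\partial w_1\wedge\dots\wedge\partial w_r$ on a set of positive measure. So
${\cal H}^p=0$ for $p<r$. By analytic continuation, the elements of
${\cal H}^r$ are everywhere decomposable and pointwise proportional. In view
of Theorem \ref{exist}, it remains to show that $r=d$.

Bounded psh functions are constant on the fibres of the $\Gamma$-reduction.
Hence $r\le d$.

For the converse we follow \cite[3.2]{Gro}. Fix $\alpha\ne0$ in ${\cal H}^r$.
Its translates generate an invariant coherent subsheaf of rank one of
$\Omega^r_{\tX}$, which descends to $X$. On a suitable smooth modification
$X'$ of $X$, this subsheaf gives a line bundle
${\cal M}\subset\Omega^r_{X'}$. The lift of ${\cal M}$ to the induced
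covering $\tX'$ is generated by the sections $\gamma^*\alpha$.

The series $\sum_\gamma|\gamma^*\alpha|^2$ converges locally uniformly. By
the maximum principle, it also does so for a metric on ${\cal M}$. We obtain
a holomorphic map and a continuous function
$$
\Psi=[\gamma^*\alpha]_{\gamma\in\Gamma}:\tX'\to{\mathbb P}(\ell^2\Gamma),
\qquad R=\frac{|\alpha|^2}{\sum_\gamma|\gamma^*\alpha|^2}.
$$
Since $\sum_\gamma R\circ\gamma=1$, Dini's theorem shows that $R$ tends to
$0$ at infinity. Now $R$ is constant on the fibres of $\Psi$. So the fibre
through any point where $\alpha\ne0$ is a compact analytic set.

Near such a point, the closed decomposable form $\alpha$ defines a foliation
of codimension $r$. We have $d(\gamma^*\alpha/\alpha)\wedge\alpha=0$, so
$\Psi$ is constant on the leaves. The compact fibres thus have dimension at
least $n-r$. Hence $d\le r$. \qed

In particular the $L^2$ Betti number of $\tX$ in degree $d$ is positive. If
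$X$ is aspherical, its universal covering has $d=n$. So an infinite dispersive
group that is the fundamental group of an aspherical compact K\"ahler
$n$-fold has positive $n$-th $L^2$ Betti number.

\subsection{The Euler characteristic of the canonical bundle}

\begin{theo}\label{euler}
Let $X$ be a compact K\"ahler $n$-fold. Assume that $X$ has a Galois covering
of $\Gamma$-dimension $n$ with infinite dispersive group. This holds, for
instance, if $\pi_1(X)$ is generically large and acylindrically hyperbolic.
Then
$$
\chi(X,K_X)=h^0_2(\tX,K_X)>0,
$$
and $X$ is projective of general type.
\end{theo}
\pf We have $h^q_2(\tX,K_X)=h^0_2(\tX,\Omega_X^{n-q})$. By Theorem
\ref{main}, this is positive for $q=0$ and zero for $q>0$. The first
assertion follows from the $L^2$ index theorem \cite{Ati}, \cite{Eys3}.

Since $d=n$, a very general point is isolated in its compact fibre under
$\Psi$. So $\Psi$ is an immersion somewhere. The Fubini--Study metric then
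induces on ${\cal M}\subset K_{X'}$ a metric whose curvature is semipositive,
and positive at some point. By the Siu--Demailly theorem \cite{Dem85},
${\cal M}$ is big. Hence $K_X$ is big, and the K\"ahler manifold $X$ is
projective. \qed

\subsection{Invariance under deformation}

\begin{theo}\label{deform}
Let $(X_t)_{t\in B}$ be the fibres of a proper holomorphic submersion over a
ball, all connected and K\"ahler. Let $\Gamma$ be an infinite dispersive
quotient of their common fundamental group. Then the $\Gamma$-dimension of
the associated coverings $\tX_t$ does not depend on $t$.
\end{theo}
\pf Locally on $B$, the Kodaira--Spencer stability theorem provides a smooth
family of K\"ahler structures on one compact manifold. The reduced $L^2$ de
Rham cohomology $V$ of its covering, in degree $p$, is a Hilbertable space
independent of $t$.

Harmonic representatives are obtained by projecting away from the closure of
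the exact forms. This subspace is fixed, and the scalar product varies
continuously in norm. So the map sending a class in $V$ to its harmonic
representative is norm continuous in $t$. The pointwise projection onto forms
of type $(p,0)$ is norm continuous too.

Compose these two maps and take the cohomology class. We get a norm
continuous family of idempotents of $V$, whose images are isomorphic to
${\cal H}^p(\tX_t)$. A nonzero idempotent has norm at least $1$. The set of
$t$ with ${\cal H}^p(\tX_t)=0$ is therefore open and closed. By Theorem
\ref{main}, the $\Gamma$-dimension is the least $p$ for which
${\cal H}^p(\tX_t)\ne0$, so it is constant. \qed

\end{document}
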